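\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=3em}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fs}{\mathfrak s}
\newcommand{\der}{\partial}
\newcommand{\Td}{T^{\partial}}
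\newcommand{\LdO}{\cL^{\cO,\partial}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\dgen}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\an}{an}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Closed exponential $H_T$-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $H_T$-field is a model of an o-minimal theory $T$ with a compatible derivation that behaves like differentiation of germs at $+\infty$. We prove that the theory of $H_T$-fields has a model companion whenever $T$ is model complete, defines an exponential function, and is differentially algebraic over a power bounded reduct. This covers the Pfaffian closures of the real field and of $\R_{\an}$. For such a structure on the reals, the maximal Hardy fields closed under its definable functions are models of the model companion, and they are all elementarily equivalent. The main step holds for every o-minimal theory with exponentiation, including transexponential ones: over an $\omega$-free $H_T$-field, a first-order contraction principle is equivalent to the convergence of all pseudocauchy sequences governed by definable differential equations.
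\end{abstract}
\maketitle

\section{Introduction}

Let $\cR$ be an o-minimal expansion of the real exponential field $\R_{\exp}$, for instance the Pfaffian closure of the real field~\cite{Sp99}. An \emph{$\cR$-Hardy field} is a Hardy field that contains $\R$ and is closed under all functions definable in $\cR$. It is a model of the theory of $\cR$, and its derivation satisfies the chain rule for these functions. Here are three sources of fields with these two properties.
\begin{enumerate}[label=(\arabic*)]
\item The germs at $+\infty$ of the unary functions definable in $\cR$ form an $\cR$-Hardy field.
\item Let $y$ solve a definable system $y'=\Phi(t,y)$ on a half-line. Call $y$ \emph{non-oscillating} if for each definable set $X$, the point $(t,y(t))$ is eventually in $X$ or eventually outside $X$. Such a solution generates an $\cR$-Hardy field, which by Zorn's lemma lies in a maximal one.
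\item The field $\T$ of transseries, with its exponential function, is a formal counterpart of an $\R_{\exp}$-Hardy field.
\end{enumerate}
These are examples of \textbf{$H_T$-fields}, where $T$ is the theory of $\cR$. Kaplan introduced this class for arbitrary o-minimal $T$ and set the goal of finding its model companion~\cite{Ka23}. For real closed fields, this is the main theorem of the book of Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH17}, who later showed that all maximal Hardy fields are elementarily equivalent~\cite{ADH24}. For power bounded $T$, Kaplan constructed Liouville closures~\cite{Ka23} and studied immediate extensions~\cite{Ka22}, and Kaplan and Pynn-Coates found the model completion of the related class of monotone $T$-convex $T$-differential fields~\cite{KPC}. Their proof rests on the Jacobian property and on spherically complete immediate extensions. Both are lost when $T$ defines an exponential function (for the latter, see~\cite{KKS97}), as is monotonicity. Even the model completeness of $\T$ with exponentiation is listed as open in~\cite{Ka24}.

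From now on, $T$ is a complete, model complete o-minimal theory that defines an exponential function. We call $T$ \emph{differentially algebraic} over a reduct $T_0$ if the partial derivatives of all orders of any $\emptyset$-definable function, evaluated at a generic point, have finite rank in the sense of $T_0$.

\begin{theorem*}
Suppose that $T$ is differentially algebraic over a power bounded reduct. Then the theory of $H_T$-fields has a model companion, the theory of closed $H_T$-fields. Its models with small derivation are all elementarily equivalent, and in each model the constant field carries only its structure as a model of $T$.
\end{theorem*}

The hypothesis holds for the Pfaffian closure of any polynomially bounded structure with analytic cell decomposition, such as the real field or $\R_{\an}$, and for the intermediate structures that define $\exp$. Over the reals, the model companion has natural models.

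\begin{theorem*}
Suppose that the theory of $\cR$ satisfies the same hypothesis. Then all maximal $\cR$-Hardy fields are existentially closed and elementarily equivalent, in the language with the derivation and all definable functions. For a definable family of systems $y'=\Phi_c(t,y)$, the set of real parameters $c$ admitting a non-oscillating solution is definable in $\cR$.
\end{theorem*}

Informally, an $H_T$-field is \emph{closed} if:
\begin{enumerate}[label=(\arabic*)]
\item it is $\omega$-free in the sense of~\cite{ADH17};
\item it has a solution to every equation $Az=R(z,\dots,z^{(r-1)})$, where $A$ is a monic linear differential operator of order $r$ and $R$ is a definable function that is small and has a small Lipschitz constant.
\end{enumerate}
The second axiom takes over the role of $\Td$-henselianity in~\cite{KPC}. Most of our work concerns these axioms and needs no further hypothesis on $T$. In particular, it applies to the transexponential structures of Chernikov, Kaplan, and Padgett~\cite{CKP26}.

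\begin{theorem*}
Every $H_T$-field has a closed extension. If $K$ is $\omega$-free, then so is every $\Td$-algebraic extension of $K$, and $K$ has a closed $\Td$-algebraic extension that embeds over $K$ into every closed extension of $K$.
\end{theorem*}

Two observations replace the tools of the power bounded case. First, a definable bijection between two cuts given by pseudocauchy sequences is almost affine. Applied to the derivatives of a pseudolimit one at a time, this shows that a minimal equation for the pseudolimit is almost linear over an $\omega$-free Liouville closed field. Second, the $H$-field axiom is a convex condition on the highest derivative. Hence two different differential types in the same cut produce a solution of a differential equation in that cut.

Part (ii) of our one-variable Lemma~\ref{lem:cut} is a form of Freni's orthogonality of weakly immediate and residual cuts~\cite{Fr24}, and mean value arguments close to those for part (i) appear in~\cite{Fr25}. Our order and slope of a nest adapt the minimal functions in implicit form of~\cite{Ka22,KPC}. The three nests of Section~\ref{sec:omega} and the outline of the embedding theorem come from~\cite{ADH17}. For differential polynomials, the counterpart of the third theorem is in Chapters 13 and 14 of that book; of those chapters, its proof here uses only Fact~\ref{fact:newt}. We do not decide whether a model companion exists for every $T$, nor do we check that $\T$ with restricted analytic functions is closed.

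\subsection{Organization of the paper}
Section~\ref{sec:background} collects what we use from the literature. Section~\ref{sec:nests} studies definable functions of the derivatives of a pseudolimit, and Section~\ref{sec:omega} applies this to $\omega$-freeness. Closed $H_T$-fields are treated in Section~\ref{sec:closed}, which completes the third theorem. The first theorem is proved in Section~\ref{sec:companion}, by way of a criterion that makes sense for all $T$, and the second in Section~\ref{sec:hardy}.

\section{Background}\label{sec:background}

\subsection{Notation and conventions}
The letters $i,j,r,N$ denote natural numbers. The language of $T$ is $\cL$, and $K\models T$. The exponential function is $\emptyset$-definable~\cite{Mi96}. \emph{Definable} means $\cL(K)$-definable, and we identify a definable set or function with its extensions to larger models. We write $K\gen A$ for the definable closure of $K\cup A$; \emph{independence} and \emph{rank} refer to this closure. A definable function is $C^N$ near any independent tuple, for each $N$. Its partial derivatives are $D_0f,D_1f,\dots$, or $Df$ if $f$ is unary. A definable property of an element $y\notin K$ holds \emph{near $y$}, that is, on an interval around $y$ with endpoints in $K\cup\{\pm\infty\}$. We use the maximum norm $\|u\|$ on tuples. For sets $X,Y$ of positive elements, $X\approx Y$ means that each element of either set is greater than or equal to some element of the other.

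\subsection{Background on $T$-convex valuation rings}
A convex subring $\cO\subseteq K$ has maximal ideal $\fo$, residue field $\res K$, valuation $v$, and value group $\Gamma_K$. As usual, $f\preceq g$, $f\prec g$, and $f\asymp g$ mean $vf\geq vg$, $vf>vg$, and $vf=vg$, and $f\sim g$ means $f-g\prec g$. The ring $\cO$ is \textbf{$T$-convex} if it is closed under the continuous $\emptyset$-definable functions $K\to K$. The convex hull of an elementary substructure is $T$-convex.

\begin{fact}[{\cite[Main Lemma 3.6]{DL95}, \cite[Sections 1 and 5]{vdD97}}]\label{fact:convex}
Let $\cO$ be $T$-convex.
\begin{enumerate}
\item If $\cO<t<K^{>\cO}$, then the only $T$-convex ring of $K\gen t$ that lies over $\cO$ and omits $t$ is the convex hull of $\cO$.
\item If $t$ belongs to a $T$-convex ring lying over $\cO$ and its residue $\bar t$ is not in $\res K$, then $\res K\gen t=(\res K)\gen{\bar t}$.
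\item Suppose that $\cO=C+\fo$ for an elementary substructure $C$. If $f$ is definable and $f(c)\in\cO$ for all large $c\in C$, then there is a function $\bar f$ definable in $C$ with $f(c)-\bar f(c)\prec1$ for all large $c\in C$.
\item \textup{(Wilkie inequality.)} Let $T_0$ be a power bounded theory with field of exponents $\Lambda$. If $E\subseteq L$ is an extension of $T_0$-convex valued fields of finite $T_0$-rank, then $\dim_\Lambda(\Gamma_L/\Gamma_E)$ is finite.
\end{enumerate}
\end{fact}

\subsection{Background on $H_T$-fields}
A \textbf{$T$-derivation} is a map $\der\colon a\mapsto a'$ on $K$ that satisfies the chain rule for all $\emptyset$-definable $C^1$-functions with open domain. We put $a^\dagger=a'/a$, $J^ra=(a,a',\dots,a^{(r)})$, and $K\dgen a=K\gen{a,a',\dots}$. An element $a$ is \textbf{$\Td$-algebraic} over $K$ if some $J^ra$ is dependent over $K$, and an extension is $\Td$-algebraic if all its elements are.

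\begin{fact}[{\cite[Lemmas 2.12 and 2.13]{FK21}}]\label{fact:der}
Let $b$ be a tuple independent over $K$. Then $\der$ extends uniquely to a $T$-derivation on $K\gen b$ with any prescribed values at $b$. For each definable $f$ there are a definable function $f^{[\der]}$ and a definable set containing $b$ on which $f(u)'=f^{[\der]}(u)+\sum_iD_if(u)u_i'$, in every extension with a $T$-derivation.
\end{fact}

Let $C=\ker\der$, an elementary substructure of $K$, and let $\cO$ be its convex hull. Then $K$ is an \textbf{$H_T$-field} if $\cO=C+\fo$ and $a'>0$ for all $a>\cO$. We use the language $\LdO=\cL\cup\{\cO,\der\}$, and an \emph{extension} of an $H_T$-field is an $H_T$-field unless we say otherwise. The class is closed under unions of chains, so every $H_T$-field has an existentially closed extension. The derivation is \textbf{small} if $\der\fo\subseteq\fo$. The \textbf{Hardy field} of a model $C$ of $T$ is the $H_T$-field $C\gen t$ with $t>C$, $t'=1$, and constant field $C$.

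\begin{assumption}
Henceforth $K$ is an $H_T$-field with $K\neq C$, and $k,\ell$ range over $K^{>\cO}$.
\end{assumption}

We recall some rules valid in all $H$-fields~\cite[Chapters 9 and 10]{ADH17}. If $0\neq g\not\asymp1$, then $f\preceq g\Rightarrow f'\preceq g'$ and $f\prec g\Rightarrow f'\prec g'$. The converses hold if $g\succ1$ or $f\not\asymp1$. In particular,
\begin{equation}\label{eq:active}
k\preceq\ell\quad\Longrightarrow\quad\ell'/\ell^2\prec k'\preceq\ell'.
\end{equation}
Put $\delta_\ell=(1/\ell')\der$. Then $\delta_\ell\cO\subseteq\fo$, and $K$ is also an $H_T$-field with the derivation $\delta_\ell$. If $x>\cO$ and $x'=1$, then for $z\neq0$, $h\geq1$, and $N\geq1$ these rules give
\begin{equation}\label{eq:rules}
h^\dagger\preceq h^{1/N},\qquad z^{(i)}\preceq z\,(1+|z^\dagger|)^i,\qquad z^\dagger\succ1\Rightarrow z^{(i)}\sim z\,(z^\dagger)^i,\qquad z\not\asymp1\Rightarrow z^\dagger\succ x^{-2}.
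\end{equation}
A \textbf{gap} is an element $\gamma>0$ with $f'\prec\gamma\prec\ell'$ for all $f\in\cO$ and all $\ell$. If $K$ has no gap, then it has \textbf{asymptotic integration}: for each $f\neq0$ there is $s\not\asymp1$ with $s'\sim f$~\cite[Section 9.2]{ADH17}. We recall $\omega$-freeness in Section~\ref{sec:omega}.

\begin{fact}[{\cite[Theorem 14.0.1]{ADH17}}]\label{fact:newt}
If $K$ is $\omega$-free and has no proper immediate differentially algebraic extension as an asymptotic field, then $K$ is newtonian.
\end{fact}

We need one consequence of newtonianity. Suppose $x>\cO$ and $x'=1$, let $A\in K[\der]$ be monic of order $r\geq1$, and let $f\in K^\times$. Then
\begin{equation}\label{eq:linear}
As=f\quad\text{for some }s\preceq x^{2r}f.
\end{equation}
Indeed, when $A(x^{2r}fY)-f$ is written in terms of any $\delta_\ell$, the coefficient of $\delta_\ell^rY$ is $x^{2r}(\ell')^rf\succ f$. So this differential polynomial has Newton degree one, and hence a zero in $\cO$.

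\section{Nests}\label{sec:nests}

\subsection{Definable functions at an immediate cut}
This subsection does not involve the derivation. Let $V$ be a convex subring of $K$. An element $y\notin K$ of a $T$-extension is \textbf{$V$-immediate} if for every $a\in K$ there are $a_1\in K$ and $e\in K^{>V}$ with $e|y-a_1|\leq|y-a|$. In that case $a_1$ can be found on either side of $y$. Put
\[
M(y)=\{m\in K:|y-a|<m\text{ for some }a\in K\}.
\]
Then $M(y)\approx\{|y-a|:a\in K\}$, and for each $m\in M(y)$ there is $e\in K^{>V}$ with $m/e\in M(y)$.

\begin{lemma}\label{lem:cut}
Let $y$ be $V$-immediate and let $f$ be definable.
\begin{enumerate}
\item If $f(y)$ is $V$-immediate, then $M(f(y))=cM(y)$ for some $c\in K^>$.
\item If $|f(y)|<K^{>V}$, then $|f(y)-c|\leq1/e$ for some $c\in V$ and $e\in K^{>V}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a definable function $g$ with $g(y)\neq0$, there are two cases.

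(a) Suppose $|Dg(y)/g(y)|\leq1/m$ for some $m\in M(y)$. This holds near $y$. Take $a\in K$ near $y$ with $|y-a|\leq m/e$, where $e\in K^{>V}$. Then $|g(y)/g(a)-1|\leq2/e$.

(b) Otherwise $\rho=g/Dg$ satisfies $|\rho(y)|<M(y)$. Then $|D\rho|<1/2$ near $y$. For if $|D\rho|\geq1/2$ near $y$, then moving to $a\in K$ in the direction in which $|\rho|$ decreases gives $|\rho(y)|\geq|y-a|/2$.

For (i), take $g=Df$. In case (a), $Df/g(a)$ lies in $[1/2,2]$ near $y$, so $c=|g(a)|$ works. In case (b), put $h=\rho g$, so that $Dh=(1+D\rho)Df$. Near $y$, the function $h$ is monotone and of constant sign, and
\[
\tfrac23|h(a)-h(y)|\ \leq\ |f(a)-f(y)|\ \leq\ 2|h(a)-h(y)|.
\]
For $a\in K$ on the side where $|h|$ is smaller, $|f(a)-f(y)|\leq2|h(y)|$. On the other hand, $|Dh/h|\geq1/(3|\rho(y)|)$ within distance $|\rho(y)|$ of $y$, and every $a\in K$ is farther from $y$ than this. Hence all $a\in K$ near $y$ satisfy $|h(a)-h(y)|\geq|h(y)|/4$, and so $|f(a)-f(y)|\geq|h(y)|/6$. The elements of $K$ near $f(y)$ have the form $f(a)$, so $f(y)$ is not $V$-immediate. Thus case (b) does not occur.

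For (ii), assume $f(y)\neq0$ and take $g=f$. In case (a), $c=f(a)$ works. In case (b), we claim that $c=0$ works. If not, then after replacing $f$ by $\pm f^{\pm1}$ we have $1\leq f(y)<K^{>V}$. On the side of $y$ where $f$ is smaller, $1/2<f(a)\in V$ for $a\in K$ near $y$. Take such $a,a_1$ with $e|y-a_1|\leq|y-a|$ and $e>V$. For $u$ between them, $|\rho(u)|\leq|\rho(y)|+|u-y|/2\leq|u-y|$. Comparing $\log f$ with $\log|u-y|$ gives $f(a_1)/f(a)\geq e$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $u$ be an $r$-tuple independent over $K$, and let $X\subseteq K^>$ be such that every definable set containing $u$ contains $u+[-\eta,\eta]^r$ for some $\eta\in X$. If $f$ is definable and $|f(u)|\leq c\in K$, then $|D_if(u)|\leq2c/\eta$ for some $\eta\in X$.
\end{lemma}
\begin{proof}
On such a cube we can arrange that $f$ is $C^2$, $|f|\leq c$, and $D_i^2f$ has constant sign. In one of the two directions along the $i$th axis, $D_if$ keeps its sign and $|D_if|\geq|D_if(u)|$. Apply the mean value theorem.
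\end{proof}

\subsection{The order of a nest}
A \textbf{nest} $\fa$ in $K$ is a nonempty chain of balls $a+m\cO$, with $m>0$, that has no least member. Let $M=M(\fa)$ be the upward closure in $K$ of the set of radii. For $m\in M$, let $a_m$ be a center of a ball of $\fa$ of radius at most $m$. An element $y$ of an ordered field extension \textbf{realizes} $\fa$ if $y-a_m\preceq m$ for all $m\in M$. This is independent of the convex valuation ring over $\cO$ used to interpret $\preceq$. The nest \textbf{converges} if it is realized in $K$, and \textbf{diverges} otherwise. A divergent nest determines a cut in $K$. The realizations $y$ of divergent nests are exactly the $\cO$-immediate elements, and $M(y)=M(\fa)$.

For $m\in M$, let $p_i^{m,\ell}$ be the affine function of $Y_0,\dots,Y_i$ over $K$ with
\[
p_i^{m,\ell}(J^iY)=\delta_\ell^i\big((Y-a_m)/m\big).
\]
Its coefficient of $Y_i$ is $1/(m(\ell')^i)$. The \textbf{polydisc} $P_r(m,\ell)$ consists of the $r$-tuples $u$ with $p_i^{m,\ell}(u)\preceq1$ for $i<r$. It contains $J^{r-1}y$ whenever $y-a_m\preceq m$, in any valued differential field over $K$ whose valuation ring is closed under $\delta_\ell$. If $n\preceq m$ and $k\preceq\ell$, then $\delta_\ell\in\cO[\delta_k]$, so $p_i^{m,\ell}\in\cO+\sum_{j\leq i}\cO p_j^{n,k}$. Hence $P_r(n,k)\subseteq P_r(m,\ell)$. If $n\prec m$, then the coefficients of the $p_j^{n,k}$ lie in $\fo$. In that case a definable parallelotope $\{u:|p_i^{m,\ell}(u)|\leq c\text{ for }i<r\}$ with $c\in C$ lies between the two polydiscs, in every extension.

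Fix a realization $y$ of $\fa$ in an elementary extension of $K$. Put $b_i=y^{(i)}$ and $K_i=K\gen{b_0,\dots,b_{i-1}}$, valued by the convex hull of $\cO$. The conditions $p_i^{m,\ell}(b_0,\dots,b_{i-1},Y)\preceq1$ define a nest $\fa_i$ in $K_i$, with radii $m(\ell')^i$, that is realized by $b_i$. The \textbf{order} of $\fa$ is the least $i$ such that $\fa_i$ converges in $K_i$, or $\infty$ if there is none. Thus $\fa$ diverges if and only if its order is positive.

Call a $T$-extension of $K$ \textbf{tight} if each of its elements $f$ satisfies $|f|\geq\ell$ or $|f-c|\leq1/\ell$ for some $\ell\in K^{>\cO}$ and $c\in C$. A tight extension has just one convex subring lying over $\cO$.

\begin{lemma}\label{lem:tower}
Suppose that $\fa$ has order at least $r$, and put $b=(b_0,\dots,b_{r-1})$.
\begin{enumerate}
\item The tuple $b$ is independent over $K$, and every definable set containing $b$ contains some $P_r(m,\ell)$.
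\item Let $V\supseteq\cO$ be a convex subring of $K$ such that for each $m\in M$ there is $n\in M$ with $m/n>V$. Then each $f\in K_r$ with $|f|<K^{>V}$ is within $1/e$ of an element of $V$, for some $e\in K^{>V}$. In particular, $K_r$ is tight.
\item If $i<r$ and a nest $\fc$ in $K$ is realized in $K_{i+1}$ but not in $K_i$, then $cM(\fc)\approx\{m(\ell')^i:m\in M,\ \ell>\cO\}$ for some $c\in K_i^>$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\fa_i$ with $i<r$ determines a cut in $K_i$. By induction, $b$ is independent and every tuple lying in all $P_r(m,\ell)$ has the $\cL$-type of $b$ over $K$. Compactness gives (i). In (ii), $b_i$ is immediate with respect to the convex hull of $V$ in $K_i$, so we can apply Lemma~\ref{lem:cut}(ii) inductively. Part (iii) is Lemma~\ref{lem:cut}(i) over $K_i$.
\end{proof}

It follows that the order does not depend on $y$, and that no realization of a nest of infinite order is $\Td$-algebraic. The order is unchanged if we replace $\der$ by some $\delta_\ell$, or \textbf{rescale} $\fa$ by multiplying it by a positive element. Indeed, both operations act on jets by triangular linear maps that preserve the system of polydiscs.

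\subsection{Equations along a nest}
Let $r\geq1$, let $b=(b_0,\dots,b_{r-1})$ be independent over $K$, and let $G\colon K^r\to K$ be definable. We write
\[
F(y)=y^{(r)}-G(J^{r-1}y),
\]
and we let $\der_G$ be the extension of $\der$ to a $T$-derivation on $K\gen b$ for which $b=J^{r-1}b_0$ and $F(b_0)=0$.

\begin{lemma}\label{lem:convex}
Suppose that $K\gen b$ is tight. Let $y_1,y_2$ lie in extensions of $K$, let both $J^{r-1}y_j$ have the $\cL$-type of $b$ over $K$, and suppose $F(y_1)\leq0\leq F(y_2)$. Then $(K\gen b,\der_G)$ is an $H_T$-field with constant field $C$.
\end{lemma}
\begin{proof}
Let $f$ be definable with $f(b)>C$. By Fact~\ref{fact:der}, there is a definable $g$ with $\der_Gf(b)=g(b)$ and
\[
f(J^{r-1}y_j)'=g(J^{r-1}y_j)+D_{r-1}f(J^{r-1}y_j)\,F(y_j).
\]
The left side is positive, since $f(b)\geq\ell$ for some $\ell$. For one of $j=1,2$, the last term is at most $0$. So $g(b)>0$. In particular, no infinite element and no nonzero infinitesimal is a constant, so tightness gives the rest.
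\end{proof}

By compactness and Lemma~\ref{lem:tower}, we obtain:

\begin{corollary}\label{cor:sign}
Suppose that $\fa$ has order at least $r$ and that $F$ takes both signs on each ball of $\fa$. Then $(K_r,\der_G)$ is a tight extension of $K$ in which $b_0$ is a zero of $F$ realizing $\fa$.
\end{corollary}

For the rest of this section, $\fa$ is divergent of finite order $r$. Then there is a definable $G$ such that $G(b)$ realizes $\fa_r$. We call $G$ a \textbf{slope} of $\fa$, and we equip $K_r$ with $\der_G$. We do not claim yet that $K_r$ is an $H_T$-field.

\begin{lemma}\label{lem:small}
The valuation ring of $K_r$ is closed under each $\delta_\ell$. Consequently, every nest in $K$ that is realized in $K_r$ has finite order.
\end{lemma}
\begin{proof}
Let $f(b)\preceq1$. Lemma~\ref{lem:cauchy} over $K_{r-1}$ gives $D_{r-1}f(b)\,m(k')^{r-1}\preceq1$ for some $m\in M$ and $k\leq\ell$. In the elementary extension containing $y$, the derivative of $f(b)$ is $\prec\ell'$. It differs from $\der_Gf(b)$ by $D_{r-1}f(b)(b_r-G(b))$, which is $\preceq k'$ because $b_r-G(b)\preceq m(k')^r$. This proves the first claim. Hence the jets of an element of $K_r$ realizing a nest lie in the polydiscs of that nest. As $K_r$ has finite rank over $K$, the nest cannot have infinite order.
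\end{proof}

Put $\theta_\ell=\ell''/\ell'$, so that $(\ell')^r\delta_\ell^r=(\der-(r-1)\theta_\ell)\cdots(\der-\theta_\ell)\der$.

\begin{lemma}\label{lem:linearize}
There is $N$, depending only on $r$, with the following property. If $m\in M$, $e\in K$, $e\geq\ell$, and $m/e<M$, then
\[
\der^r-\sum_{i<r}D_iG(b)\,\der^i\ =\ m(\ell')^r\big(\delta_\ell^r+\beta_1\delta_\ell^{r-1}+\dots+\beta_r\big)m^{-1}
\]
in $K_r[\der]$, with all $\beta_i\preceq e^N$. In particular, $D_{r-1}G(b)-rm^\dagger-\binom r2\theta_\ell\preceq e^N\ell'$.
\end{lemma}
\begin{proof}
Write $p_i=p_i^{m,\ell}$ and $u=(p_i(b))_{i<r}$. Define $\widehat G$ by
\[
Y_r-G(Y_0,\dots,Y_{r-1})=m(\ell')^r\big(p_r-\widehat G(p_0,\dots,p_{r-1})\big).
\]
Then $\widehat G(u)\preceq1$. Differentiating at $b$ gives the operator identity, with $\beta_{r-i}=-D_i\widehat G(u)$. Let $n\leq m$ be in $M$ and let $k\leq\ell$. We have $m/n\leq e$, $\ell'/k'\preceq e^2$, and $\delta_\ell(e^j\cO)\subseteq e^{j+1}\cO$. So $\delta_k^i\circ(m/n)\in e^N\cO[\delta_\ell]$ for $i<r$, with $N$ depending only on $r$. Thus in the coordinates $p_0,\dots,p_{r-1}$, the polydisc $P_r(n,k)$ contains the cube of radius $e^{-N}$ around $u$. Now apply Lemmas~\ref{lem:tower}(i) and~\ref{lem:cauchy}.
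\end{proof}

\section{$\omega$-freeness}\label{sec:omega}

\subsection{Three nests}
Let $S(\ell)=\theta_\ell'-\theta_\ell^2/2$ be the Schwarzian derivative. We use the identities
\begin{equation}\label{eq:schwarz}
S(\log\ell)=S(\ell)+\tfrac12(\ell^\dagger)^2,\qquad y'-\tfrac12y^2=S(\ell)+(\ell')^2\big(\delta_\ell u-\tfrac12u^2\big)\ \text{ for }y=\theta_\ell+\ell'u.
\end{equation}
For $k\preceq\ell$, \eqref{eq:active} gives $\log k'-\log\ell'\prec\ell$. Hence $\theta_k-\theta_\ell\prec\ell'$, and so $S(k)-S(\ell)\prec(\ell')^2$. Thus we have nests
\[
\fg=\{\log\ell'+\ell\cO\}_\ell,\qquad\fl=\{\theta_\ell+\ell'\cO\}_\ell,\qquad\fs=\{S(\ell)+(\ell')^2\cO\}_\ell,
\]
and the distance from a realization to each displayed center is strictly $\prec$ the radius. Put $M_0=K^{>\cO}$ and $M_j=\{(\ell')^j:\ell>\cO\}$ for $j\geq1$; the radii of the three nests are $M_0$, $M_1$, and $M_2$. To check that an element realizes one of these nests, we may lose a fixed power of $\ell$ in the estimates, since $\ell$ can be replaced by its roots. An element $g\in K$ realizes $\fg$ if and only if $\exp g$ is a gap.

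Consider a valued differential field over $K$ whose valuation ring is closed under each $\delta_\ell$. If $y$ realizes $\fg$ there, then $y'$ realizes $\fl$. If $y$ realizes $\fl$, then $y'-y^2/2$ realizes $\fs$. We call $K$ \textbf{$\omega$-free} if $\fs$ diverges; this agrees with~\cite[Section 11.7]{ADH17}. In that case $\fg$ and $\fl$ diverge too, and $K$ has asymptotic integration. A union of a chain of $\omega$-free $H_T$-fields is $\omega$-free.

\begin{lemma}\label{lem:ratio}
Let $c>0$ lie in a $T$-extension of $K$. If $cM_j\approx M_i$ with $i\neq j$, then $(\log c)/(i-j)$ realizes $\fg$.
\end{lemma}
\begin{proof}
For each $\ell$, the set $M_j$ has an element $\leq\ell(\ell')^j$, and all its elements are $\geq\ell^{-2j}(\ell')^j$. The same holds for $i$. So $c/(\ell')^{i-j}$ lies between two powers of $\ell$, and its logarithm is $\prec\ell$.
\end{proof}

\begin{lemma}\label{lem:derived}
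Suppose that $\fg$ diverges, and let $\fa$ be a nest of order $1$ with $M(\fa)=M_0$. Then the nest $\{a_\ell'+\ell'\cO\}_\ell$ converges. In particular, if $\fg$ and $\fl$ diverge, then $\fg$ has order at least $2$.
\end{lemma}
\begin{proof}
A slope $G$ of $\fa$ satisfies $G(b)-a_\ell'\preceq\ell\ell'$ for all $\ell$, so $G(b)\in K_1$ realizes the nest in question. If that nest diverges, then $cM_1\approx M_0$ with $c\in K$ by Lemma~\ref{lem:tower}(iii), and $\fg$ converges by Lemma~\ref{lem:ratio}.
\end{proof}

\begin{theorem}\label{thm:omega}
Suppose that $K$ is $\omega$-free. Then $\fg$, $\fl$, and $\fs$ have infinite order.
\end{theorem}
\begin{proof}
Suppose that $\fa=\fs$ has finite order $r$, with slope $G$. Lemma~\ref{lem:linearize}, with $m=(\ell')^2$ and $e=\ell^4$, gives
\[
D_{r-1}G(b)-\big(2r+\tbinom r2\big)\theta_\ell\ \preceq\ \ell^{4N}\ell'
\]
for all $\ell$. So $\fl$ is realized in $K_r$. Take $i<r$ least such that $\fg$ or $\fl$ is realized in $K_{i+1}$. Neither is realized in $K_i$, so Lemma~\ref{lem:tower}(iii) gives $cM_j\approx M_{i+2}$ with $c\in K_i$ and $j\in\{0,1\}$. By Lemma~\ref{lem:ratio}, $\fg$ is realized in $K_i$, a contradiction.

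If $\fg$ or $\fl$ had finite order, then the associated field $(K_r,\der_G)$ would realize $\fs$, contradicting Lemma~\ref{lem:small}.
\end{proof}

\begin{corollary}\label{cor:persist}
Let $L$ be a $\Td$-algebraic extension of an $\omega$-free $K$. Then $L$ is $\omega$-free and $K^{>\cO}$ is coinitial in $L^{>\cO_L}$.
\end{corollary}
\begin{proof}
A realization of the nest $\fs$ of $L$ realizes that of $K$. So does $S(t)$ if $\cO_L<t<K^{>\cO}$.
\end{proof}

\subsection{Existence of $\omega$-free extensions}

\begin{lemma}\label{lem:gap}
If $\gamma\in K$ is a gap, then $K$ has an extension with an element $t\succ1$ such that $t'=\gamma$.
\end{lemma}
\begin{proof}
Take $\cO<t<K^{>\cO}$. Give $K\gen t$ the convex hull of $C$ and the $T$-derivation with $t'=\gamma$. Let $f$ be definable. If $f(t)\preceq1$, then the function $\bar f$ of Fact~\ref{fact:convex}(iii) has a limit $c_0\in C$ at $+\infty$, and $f(t)-c_0\prec1$. It remains to show that $f(t)>C$ implies $g(t)>0$, where $g=f^{[\der]}+\gamma Df$. The sign of $g$ is constant near $t$, and for $a\in K$ near $t$,
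\[
g(a)=f(a)'+(\gamma-a')Df(a).
\]
Suppose $Df(t)<0$. Then $f(t)$ does not realize the cut of $t$, as otherwise $f(a)-a$ would change sign there. So $f(a)>\cO$ for $a$ near $t$. Taking $a>\cO$ gives $f(a)'>0$ and $a'>\gamma$, so $g(a)>0$.

Suppose $Df(t)\geq0$, and take $a\in C$ large. If $f(a)>\cO$ for such $a$, then $g(a)>0$. Otherwise $f(a)\in\cO$ for all large $a\in C$, and these values are unbounded in $\cO$. Since $Df$ is monotone near $t$, we have $Df(a)\succeq1$ for arbitrarily large $a\in C$. For these $a$ we have $f(a)'\prec\gamma$, so again $g(a)>0$.
\end{proof}

\begin{proposition}\label{prop:ecomega}
Every existentially closed $H_T$-field is $\omega$-free.
\end{proposition}
\begin{proof}
Such a field $K$ differs from $C$, since $C$ embeds in its Hardy field. If $g\in K$ realizes $\fg$, then Lemma~\ref{lem:gap} and existential closedness give $\ell$ with $\ell'=\exp g$. This is impossible for a gap, so $\fg$ diverges.

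Suppose that $\lambda\in K$ realizes $\fl$. Then $y'-\lambda$ takes both signs at $y=\log\ell'\pm\ell$. By Corollary~\ref{cor:sign}, a tight extension contains a realization $g$ of $\fg$ with $g'=\lambda$. By tightness, $\exp g$ is a gap there. Lemma~\ref{lem:gap} and existential closedness give $\ell$ with $\theta_\ell=\lambda$. But then $\lambda-\theta_k=k'$ for $k=\log\ell$, whereas $\lambda-\theta_k\prec k'$. So $\fl$ diverges, and $\fg$ has order at least $2$.

Finally, suppose that $s\in K$ realizes $\fs$. The function $y''-\frac12(y')^2+\exp(2y)-s$ is $\sim(\ell')^2$ at $y=\log\ell'$ and $\sim-\frac12(\ell')^2$ at $y=\log\ell'-\ell$. The same argument gives $\ell$ with $s=S(\ell)+(\ell')^2$, whereas $s-S(\ell)\prec(\ell')^2$.
\end{proof}

\section{Closed $H_T$-fields}\label{sec:closed}

\subsection{Slopes are almost linear}
In this subsection, $K$ is $\omega$-free and $\der K=K$. Thus each element of $K$ is the logarithmic derivative of a positive element. Let $\fa$ be a divergent nest of finite order $r$ with slope $G$. By Lemma~\ref{lem:small} and Theorem~\ref{thm:omega}, none of $\fg,\fl,\fs$ is realized in $K_r$. Put
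\[
V=\{0\}\cup\{d\in K^\times:M/|d|\subseteq M\}.
\]
This is a convex subring containing $\cO$. For each $e\in K^{>V}$, all sufficiently small $m\in M$ satisfy $m/e<M$. We call such pairs $(m,e)$ \textbf{admissible}.

\begin{lemma}\label{lem:V}
$V\neq\cO$.
\end{lemma}
\begin{proof}
Assume $V=\cO$. Then Lemma~\ref{lem:linearize} applies to each admissible $(m,\ell)$, with $e=\ell$.

First suppose $r\geq2$. For a monic operator $A=\der^r+\alpha_1\der^{r-1}+\alpha_2\der^{r-2}+\cdots$, consider the classical semi-invariant
\[
I(A)=\alpha_2-\tfrac{r-1}2\alpha_1'-\tfrac{r-1}{2r}\alpha_1^2.
\]
Expanding the three leading coefficients shows that $I(mAm^{-1})=I(A)$ and
\[
I\big((\ell')^r(\delta_\ell^r+\beta_1\delta_\ell^{r-1}+\cdots+\beta_r)\big)=\tfrac{r(r^2-1)}{12}S(\ell)+(\ell')^2\big(\beta_2-\tfrac{r-1}2\delta_\ell\beta_1-\tfrac{r-1}{2r}\beta_1^2\big).
\]
For the operator $A$ of Lemma~\ref{lem:linearize}, the last term is $\preceq\ell^{2N}(\ell')^2$, by Lemma~\ref{lem:small}. So a rational multiple of $I(A)\in K_r$ realizes $\fs$, a contradiction.

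Hence $r=1$. If $(m,\ell)$ is admissible and $n\leq m$ is in $M$, then $\log(m/n)\preceq\ell$, so $m^\dagger-n^\dagger\preceq\ell'$. Thus the balls $m^\dagger+\ell'\cO$ form a nest $\fm$, and $DG(b)$ realizes it by Lemma~\ref{lem:linearize}. If $\fm$ diverges, then $cM_1\approx M$ with $c\in K$, by Lemma~\ref{lem:tower}(iii). For admissible $(m,\ell)$, the quotient $m/(c\ell')$ then lies between two powers of $\ell$, so $m^\dagger-c^\dagger-\theta_\ell\preceq\ell'$. Then $DG(b)-c^\dagger$ realizes $\fl$, a contradiction.

So $\fm$ converges, and after rescaling $\fa$ it is realized by $0$. Then $\log m\preceq\ell$ for all admissible $(m,\ell)$. Hence for each $k$, all small $m\in M$ satisfy $1/k<m<k$. As $\fa$ has no least ball, $M=M_0$. Lemma~\ref{lem:derived} and $\der K=K$ give $a\in K$ with $a'-a_\ell'\preceq\ell'$ for all $\ell$. This $a$ realizes $\fa$, a contradiction.
\end{proof}

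Fix $x\in V$ with $x>\cO$ and replace $\der$ by $\delta_x$, so that $x'=1$. By~\eqref{eq:active}, the set of radii $m(\ell')^i$ of each $\fa_i$ is now $\approx M$. The next result is our substitute for the $\Td$-hensel configuration property of~\cite{KPC}.

\begin{proposition}\label{prop:hensel}
After rescaling $\fa$, there is $w\geq x$ in $V$ such that the following holds for every $N\geq1$, with $\epsilon=w^{-N}$. There are $\alpha\in[-w,w]^r$, $m_1\in M$, and a choice of the centers $a_m$ for $m\leq m_1$ in $M$, such that with $Q_m=J^{r-1}a_m+[-m,m]^r$:
\begin{enumerate}
\item $\|J^{r-1}a_m-b\|\leq\epsilon m$ and $|F(a_m)|\leq\epsilon m$;
\item $u\mapsto G(u)-\alpha\cdot u$ is $\epsilon$-Lipschitz on $Q_m$;
\item every definable set containing $b$ contains some $Q_m$, and for each $m\in M$, all small $n\in M$ satisfy $\|J^{r-1}n\|\prec m$.
\end{enumerate}
\end{proposition}
\begin{proof}
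There are two cases. In the \emph{first case}, some $m\in M$ satisfies $m/n\in V$ for all $n\in M$. We rescale so that $m=1$; then $M=\{n>0:1/n\in V\}$.

In the \emph{second case}, for each $m\in M$ there is $n\in M$ with $m/n>V$. As $(m,e)$ ranges over admissible pairs, the balls $\log m+e\cO$ form a nest $\fh$ and the balls $m^\dagger+e\cO$ form a nest $\fm$. Both have radii $K^{>V}$. This set is closed under taking roots, so again we may lose fixed powers of $e$ in estimates. By Lemma~\ref{lem:linearize} with $\ell=x$, the element $D_{r-1}G(b)/r$ realizes $\fm$.

We claim that $\fm$ converges. Otherwise $\fh$ diverges too, since the derivative of a realization of $\fh$ in $K$ realizes $\fm$. Take $i<r$ least such that $\fh$ or $\fm$ is realized in $K_{i+1}$. Lemma~\ref{lem:tower}(iii) gives $c\in K_i$ with $cK^{>V}\approx M$. Then $m/e^2\leq c\leq m$ for admissible $(m,e)$, so $\log c\in K_i$ realizes $\fh$. This contradiction proves the claim. We rescale so that $0$ realizes $\fm$, that is, $m^\dagger\preceq e$ for all admissible $(m,e)$.

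Write $h_n=(1+|n^\dagger|)^r$. In both cases,
\begin{equation}\label{eq:round}
\text{for each $m\in M$ there is $n\in M$ with $nh_n\preceq m$ and $n/h_n\in M$.}
\end{equation}
In the first case this follows from~\eqref{eq:rules}, which gives $h_n\preceq n^{-1/2}$ for $n\leq1$. In the second case, take $e>V$ with $m/e^r\in M$, and take $(n,e)$ admissible with $n\leq m/e^r$. Then $nh_n\preceq m$. For small enough $n_1\in M$, the element $d=n/n_1$ exceeds $V$ and $(n_1,d^{1/r})$ is admissible. So $n^\dagger=n_1^\dagger+d^\dagger\preceq d^{1/r}$, and $n/h_n\succeq n_1$.

Let $\ell\preceq x$. By~\eqref{eq:active} and~\eqref{eq:rules}, the polydisc $P_{r+1}(n,\ell)$ is a translate of an $\cO$-module lying between $x^{-2r}(n/h_n)\cO^{r+1}$ and $nh_n\cO^{r+1}$. So by~\eqref{eq:round}, the polydiscs generate the same filter as the cubes centered at $(b,G(b))$ with radii in $M$. This gives (iii) once (i) holds. It also shows that for each $m\in M$, some $a\in K$ satisfies $\|J^ra-(b,G(b))\|\leq m$.

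Next we show that each $D_iG(b)$ is bounded by an element of $V$, and lies within $1/d$ of an element of $K$ for every positive $d\in V$. In the first case, take $a$ with $|G(b)-a^{(r)}|\leq1$. Two applications of Lemma~\ref{lem:cauchy} bound the first and second partial derivatives of $G$ at $b$ by an element of $V$. These bounds hold on a cube around $b$, so $D_iG(J^{r-1}a)$ is the required approximation when $J^{r-1}a$ is close enough to $b$. In the second case, for admissible $(m,e)$ take $a$ with $|G(b)-a^{(r)}|\leq m$. Lemma~\ref{lem:cauchy} gives $|D_iG(b)|\leq2e$. Thus $|D_iG(b)|<K^{>V}$, and Lemma~\ref{lem:tower}(ii) applies.

Take $w\geq x$ in $V$ with all $|D_iG(b)|\leq w-1$. Given $N$, take $\alpha\in K^r$ with $\sum_i|D_iG(b)-\alpha_i|<\epsilon$. This inequality holds on a cube around $b$ with radius in $M$. Choose $m_1$ much smaller than this radius, and choose each $J^ra_m$ close enough to $(b,G(b))$. Since $M/w=M$, we obtain (i) and (ii).
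\end{proof}

In this situation we put $A=\der^r-\sum_{i<r}\alpha_i\der^i$. For $y,z$ in any extension with $J^{r-1}y,J^{r-1}z\in Q_m$,
\begin{equation}\label{eq:lip}
|F(y)-F(z)-A(y-z)|\leq\epsilon\|J^{r-1}(y-z)\|.
\end{equation}
Moreover, $F(a_m+z)=Az-R_m(J^{r-1}z)$, where $R_m$ is definable and $\epsilon$-Lipschitz on $[-m,m]^r$ and $|R_m(0)|\leq\epsilon m$.

\subsection{The contraction principle}
We call $K$ \textbf{closed} if it is $\omega$-free and satisfies the following first-order scheme.
\begin{enumerate}
\item[(C)] Let $w\geq x>\cO$, $m>0$, $r\geq1$, and $\epsilon=w^{-7r}$. Let $A\in K[\delta_x]$ be monic of order $r$ with coefficients in $[-w,w]$. Let $R\colon[-m,m]^r\to K$ be definable and $\epsilon$-Lipschitz with $|R(0)|\leq\epsilon m$. Then there is $z\in K$ such that $u=(z,\delta_xz,\dots,\delta_x^{r-1}z)$ lies in $[-m,m]^r$ and $Az=R(u)$.
\end{enumerate}
Taking $A=\delta_x$ and $R$ constant shows that $\der K=K$ when $K$ is closed. The next lemma is a quantitative version of~\cite[Lemma 7.5.2]{ADH17}, and we use it in the same way.

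\begin{lemma}\label{lem:wronski}
Let $w\geq x>\cO$ with $x'=1$, and let $A$ be monic of order $r\geq1$ with coefficients in $[-w,w]$. If $z_0\succ\dots\succ z_r\neq0$, then $Az_j\succ w^{-3r^2}\|J^{r-1}z_j\|$ for some $j$.
\end{lemma}
\begin{proof}
If $z_j^\dagger\succ w$, then $Az_j\sim z_j^{(r)}\succ\|J^{r-1}z_j\|$. So assume $z_j^\dagger\preceq w$, and hence $z_j^{(i)}\preceq w^iz_j$, for all $j$. The Wronskian satisfies $W(z_0,\dots,z_r)=z_0^{r+1}W(y_1,\dots,y_r)$, where $y_j=(z_j/z_0)'$. Here $y_1\succ\dots\succ y_r$ and $y_j\succ x^{-2}z_j/z_0$. By induction, $W(z_0,\dots,z_r)\succeq x^{-r(r+1)}z_0\cdots z_r$. We may replace the last row of the Wronskian matrix by $(Az_j)_j$. Hence some $j$ has $Az_j/z_j\succeq w^{-r(r+1)-r(r-1)/2}$. As $\|J^{r-1}z_j\|\preceq w^{r-1}z_j$, the result follows.
\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $K$ is $\omega$-free and has a divergent nest of finite order. Then $K$ is not existentially closed, and there are $r\geq1$, a nest $\fa$ of order at least $r$, and a definable $G\colon K^r\to K$ such that:
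\begin{enumerate}
\item $F$ takes both signs on each ball of $\fa$;
\item every closed extension of $K$ contains a zero of $F$ realizing $\fa$.
\end{enumerate}
Consequently, $(K_r,\der_G)$ is a proper tight $\Td$-algebraic extension of $K$ that embeds over $K$ into every closed extension of $K$.
\end{proposition}
\begin{proof}
The last statement follows from (i), (ii), Corollary~\ref{cor:sign}, and Lemma~\ref{lem:tower}.

First suppose that $f\in K\setminus\der K$, and let $F(y)=y'-f$. For $a\in K$, take $s_a\not\asymp1$ with $s_a'\sim f-a'$. If $s_{a_0}\prec1$ for some $a_0$, then restrict $a$ to $a_0+\fo$, where all $s_a\prec1$. The balls $a+s_a\cO$ form a chain. The ball attached to $a+s_a$ is smaller than that attached to $a$ and omits $a$, so we have a divergent nest. We have $F(a+2s_a)\sim-F(a)$, which gives (i). In an extension, any integral $y$ of $f$ realizes this nest; in the restricted case we first add a constant so that $y-a_0\prec1$. This gives (ii). By Corollary~\ref{cor:sign}, $f$ has an integral in an extension, so $K$ is not existentially closed.

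Now suppose $\der K=K$. Let $\fa$ be divergent of finite order $r$ with slope $G$. Changing the derivation and rescaling are harmless, so we can use Proposition~\ref{prop:hensel}, with $N=\max(7r,3r^2)$. Let $m\leq m_1$ be in $M$. By Lemma~\ref{lem:wronski}, there is $z\in M$ with $\|J^{r-1}z\|\prec m$ and $Az\succ\epsilon\|J^{r-1}z\|$. For $n\prec z$ in $M$, \eqref{eq:lip} gives $F(a_n\pm z)\sim\pm Az$. This proves (i).

Let $L$ be an extension of $K$ that contains, for each $m\leq m_1$ in $M$, a zero $y_m$ of $F$ with $J^{r-1}y_m\in Q_m$. We claim that some $y_m$ realizes $\fa$. Otherwise choose $n_0\succ\dots\succ n_{r+1}$ in $M$, below $m_1$, with $y_{n_j}-a_{n_{j+1}}\succ n_{j+1}$. For $j\leq r$, the elements $z_j=y_{n_j}-y_{n_{r+1}}$ satisfy $n_{j+1}\prec z_j\preceq n_j$. Also $|Az_j|\leq\epsilon\|J^{r-1}z_j\|$ by~\eqref{eq:lip}. This contradicts Lemma~\ref{lem:wronski} in $L$.

Every closed $L$ contains such zeros, by (C) for $R_m$, so (ii) holds. If $K$ were existentially closed, then $K$ itself would contain such zeros by Corollary~\ref{cor:sign}, and $\fa$ would converge.
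\end{proof}

\begin{theorem}\label{thm:closed}
An $\omega$-free $H_T$-field is closed if and only if all its nests of finite order converge. Closed $H_T$-fields are newtonian, and existentially closed $H_T$-fields are closed.
\end{theorem}
\begin{proof}
If $K$ is closed or existentially closed, then it is $\omega$-free and its nests of finite order converge, by Propositions~\ref{prop:ecomega} and~\ref{prop:step}. Conversely, assume that $K$ has these two properties.

Let $y\notin K$ lie in an immediate asymptotic field extension of $K$, ordered so that its valuation ring is convex. Then $y$ realizes a divergent nest, which has infinite order, and the jets of $y$ lie in its polydiscs. By Lemma~\ref{lem:tower}(i), each nonzero polynomial over $K$ has no zero on one of these polydiscs. So $y$ is differentially transcendental, and $K$ is newtonian by Fact~\ref{fact:newt}.

Consider an instance of (C), and arrange $x'=1$. Extend $R$ by zero, and put
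\[
F(z)=Az-R(J^{r-1}z),\qquad\nu(z)=|z|\max(w,|z^\dagger|)^r,\qquad\nu(0)=0.
\]
By~\eqref{eq:rules}, we have $\|J^rz\|\preceq\nu(z)$ and $Az\preceq\nu(z)$, and $y\preceq z$ implies $\nu(y)\preceq\nu(z)$. For $f\neq0$, the solution $s$ in~\eqref{eq:linear} satisfies $\nu(s)\preceq w^{3r}f$. This is clear if $s^\dagger\preceq w$, and otherwise $\nu(s)\asymp As=f$.

Call $z$ \emph{good} if $\nu(z)\preceq w^{3r}F(0)$ and $F(z)\preceq F(0)$. Then $0$ is good, and good elements satisfy $\|J^{r-1}z\|\prec m$. Suppose that no good element is a zero of $F$. For good $z$, choose $s_z$ with $As_z=-F(z)$ and $\nu_z:=\nu(s_z)\preceq w^{3r}F(z)$, and put $B_z=z+s_z\cO$. For good $y,z$, write $y\lhd z$ if $y\in B_z$ and $\nu_y\preceq w^{-4r}\nu_z$. This implies $B_y\subsetneq B_z$, so $\lhd$ is a strict partial order. Since $F(z+s_z)\preceq\epsilon\nu_z$, the element $z+s_z$ is good and $z+s_z\lhd z$. Thus for a maximal chain $Z$, the balls $B_z$ with $z\in Z$ form a nest.

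We have $F(z+2s_z)\sim-F(z)$, so $F$ takes both signs on each of these balls. By Lemma~\ref{lem:tower}(i), the nest has order at most $r$, so it is realized by some $y\in K$. Given $z\in Z$, take $z_2\lhd z_1\lhd z$ in $Z$. Then $F(y)\preceq\nu_{z_2}\preceq w^{-8r}\nu_z$. Hence $y$ is good and $y\lhd z$. As $z$ was arbitrary, this contradicts the maximality of $Z$.
\end{proof}

\begin{corollary}\label{cor:closure}
Every $H_T$-field has a closed extension. If $K$ is $\omega$-free, then it has a closed $\Td$-algebraic extension with constant field $C$ that embeds over $K$ into every closed extension of $K$.
\end{corollary}
\begin{proof}
For the first claim, take an existentially closed extension. For the second, iterate Proposition~\ref{prop:step}, taking unions at limit stages. Each stage is $\omega$-free by Corollary~\ref{cor:persist}. The process stops because each stage embeds into a fixed closed extension of $K$.
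\end{proof}

\section{The model companion of the theory of $H_T$-fields}\label{sec:companion}

\subsection{An embedding theorem}
In this subsection we assume that $T$ satisfies two conditions.
\begin{enumerate}[label=(T\arabic*)]
\item The Hardy field of every model of $T$ is $\omega$-free.
\item No closed $H_T$-field has a proper $\Td$-algebraic extension with the same constant field.
\end{enumerate}

\begin{theorem}\label{thm:embed}
Let $L$ and $L^*$ be closed extensions of an $\omega$-free $H_T$-field $K$, with $L^*$ $|L|^+$-saturated. Then $L$ embeds into $L^*$ over $K$.
\end{theorem}
\begin{proof}
By Zorn's lemma, we may assume that no $\omega$-free $H_T$-subfield of $L$ properly containing $K$ embeds into $L^*$ over $K$. We show in four steps that $K=L$.

\emph{Step 1: $C=C_L$.} Let $c\in C_L\setminus C$, and take a constant $c^*\in L^*$ in the same cut over $C$. As $\cO=C+\fo$, they realize the same cut over $K$. The resulting $\cL$-isomorphism $K\gen c\to K\gen{c^*}$ commutes with $\der$. By Fact~\ref{fact:convex}(ii), the two fields are $H_T$-subfields of $L$ and $L^*$, with constant fields $C\gen c$ and $C\gen{c^*}$. So the isomorphism preserves the valuation rings. The field $K\gen c$ is $\omega$-free by Corollary~\ref{cor:persist}, a contradiction.

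\emph{Step 2: $K$ is closed.} This follows from Proposition~\ref{prop:step}, Corollary~\ref{cor:persist}, and Theorem~\ref{thm:closed}.

\emph{Step 3: $L$ is tight over $K$.} By Step 1, it is enough to rule out $t\in L$ with $\cO_L<t<K^{>\cO}$. Given such $t$, take $t^*\in L^*$ with $\cO_{L^*}<t^*<K^{>\cO}$. Both $g=\log t'$ and $g^*=\log(t^*)'$ realize $\fg$, which has infinite order. By Lemma~\ref{lem:tower}, $E=K\dgen g$ is tight and is isomorphic over $K$ to $K\dgen{g^*}$. We identify these fields. By tightness, $t$ and $t^*$ realize the same cut over $E$. Both have derivative $\exp g$. So $t\mapsto t^*$ gives an $\LdO$-embedding $E\gen t\to L^*$, by Facts~\ref{fact:der} and~\ref{fact:convex}(i).

It remains to see that $E\gen t$ is $\omega$-free. Suppose that its nest $\fs$ is realized by $S(t)+q(t)(t')^2$, with $q$ definable over $E$. Let $h$ be definable over $C$ and tend to $+\infty$, and let $Sh$ be its Schwarzian derivative as a function. Since $S(h(t))=S(t)+Sh(t)(t')^2$, we have $|q-Sh|<(Dh)^2$ at $t$, and hence at all large $c\in C$. The function $\bar q$ of Fact~\ref{fact:convex}(iii) therefore satisfies $|\bar q-Sh|\leq(Dh)^2$ eventually, for every such $h$. This contradicts (T1).

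\emph{Step 4: $K=L$.} Let $y\in L\setminus K$, and take $y^*\in L^*$ in the same cut over $K$. By (T2), all jets of $y$ are independent over $K$. We claim that $J^ry$ and $J^ry^*$ have the same $\cL$-type over $K$ for every $r$. Suppose this first fails at $r$, so $r\geq1$, and put $b=J^{r-1}y$. Then there is a definable $G$ such that one of $F(y)$, $F(y^*)$ is $\leq0$ and the other is $\geq0$. By Step 3 and Lemma~\ref{lem:convex}, $(K\gen b,\der_G)$ is a proper $\Td$-algebraic extension of $K$ with constant field $C$. This contradicts (T2) and proves the claim.

Thus $y\mapsto y^*$ gives an embedding of $K\dgen y$, which preserves the valuation by tightness. Also by tightness, a realization of the nest $\fs$ of $K\dgen y$ would realize that of $L$. So $K\dgen y$ is $\omega$-free, a contradiction.
\end{proof}

\begin{corollary}\label{cor:companion}
The theory of closed $H_T$-fields is the model companion of the theory of $H_T$-fields. Moreover:
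\begin{enumerate}
\item any two closed extensions of an $\omega$-free $H_T$-field are elementarily equivalent over it;
\item the theory of closed $H_T$-fields with small derivation is complete;
\item if $K$ is closed, then every $\LdO(K)$-definable subset of $C^r$ is $\cL$-definable in $C$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem~\ref{thm:embed} and Robinson's test give model completeness, and then (i). Corollary~\ref{cor:closure} gives the first statement. A closed $H_T$-field with small derivation has an element $x$ with $x'=1$, and smallness forces $x>\cO$. This $x$ generates a copy of the Hardy field of the prime model of $T$, so (ii) follows from (i) and (T1).

For (iii), let $c,c^*$ be tuples of constants in an elementary extension of $K$ with the same $\cL$-type over $C$. As in Step 1, $K\gen c$ and $K\gen{c^*}$ are isomorphic $\omega$-free $H_T$-fields. By (i), $c$ and $c^*$ have the same $\LdO$-type over $K$. Now use compactness.
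\end{proof}

\subsection{Differentially algebraic theories}
Let $T_0$ be a reduct of $T$ that extends the theory of real closed ordered fields. We say that $T$ is \textbf{differentially algebraic over $T_0$} if, for every $\emptyset$-definable $f$ and every tuple $u$ independent over $\emptyset$ in a model of $T$, the set of all iterated partial derivatives $D^\sigma f(u)$ has finite $T_0$-rank.

Under this assumption, let $y\notin K$ be $\Td$-algebraic over $K$; here we allow $K=C$. Then $y^{(r)}=f(c,b)$, where $b=J^{r-1}y$ is independent over $K$, $c$ is an independent tuple from $K$, and $f$ is $\emptyset$-definable. The field generated over $K$ by $b$ and all $D^\sigma f(c,b)$ is closed under $\der$. Hence
\begin{equation}\label{eq:rank}
\text{the differential field $K(y,y',y'',\dots)$ has finite $T_0$-rank over $K$.}
\end{equation}

\begin{theorem}\label{thm:dalg}
If $T$ is differentially algebraic over a power bounded reduct $T_0$, then \textup{(T1)} and \textup{(T2)} hold, and hence so do all conclusions of Corollary~\ref{cor:companion}.
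\end{theorem}
\begin{proof}
Let $\Lambda$ be the field of exponents of $T_0$. For (T1), suppose that $s$ realizes $\fs$ in the Hardy field $C\gen t$, and put $E=C(t,s,s',\dots)$. Let $u\in E$ with $u>C$. Then $S(\log u)\in E$, and~\eqref{eq:schwarz} gives
\[
s-S(\log u)\ \sim\ \tfrac12(u^\dagger/\log u)^2.
\]
So $E$ has a positive element $\asymp(\log u)^2$. Iterating from $u=t$ gives infinitely many $\Lambda$-independent values in $v(E^\times)$. This contradicts~\eqref{eq:rank} and the Wilkie inequality.

For (T2), let $K$ be closed, let $L$ be a $\Td$-algebraic extension with constant field $C$, and suppose $y\in L\setminus K$. By Corollary~\ref{cor:persist}, $L$ is tight. By Theorem~\ref{thm:closed}, no element of $L$ is $\cO$-immediate over $K$. So each $f\in L\setminus K$ can be written as $a+z$ with $a\in K$ and $vz\notin\Gamma_K$, and $vz$ is determined by $f$.

Put $E=K(y,y',\dots)$, and let $U$ be the nonempty set of $u\in E^>$ with $vu\notin\Gamma_K$. For $u\in U$, write $\log u=a_u+z_u$ as above. Then $z_u\succ1$, as otherwise $u\asymp\exp a_u$. If the values $vz_{u_j}$ are distinct, then no nontrivial $\Lambda$-linear combination of the $\log u_j$ lies in $K+\cO_L$. The $vu_j$ are then $\Lambda$-independent modulo $\Gamma_K$. By~\eqref{eq:rank} and the Wilkie inequality, we can therefore choose $u\in U$ with $vz_u$ maximal.

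Put $z=|z_u|$. Then $z'=\pm(u^\dagger-a_u')\in E^>$. If $vz'\in\Gamma_K$, then $z'\asymp s'$ for some $s\not\asymp1$ in $K$, and $z\asymp s$, which is false. So $z'\in U$. Take $\ell\prec z$ in $K^{>\cO}$. By~\eqref{eq:active}, $\log z'-\log\ell'\prec z$. This contradicts the choice of $u$.
\end{proof}

\subsection{Pfaffian closures and transseries}
Let $\cP(\cR_0)$ denote the Pfaffian closure of an o-minimal expansion $\cR_0$ of the real field~\cite{Sp99}.

\begin{proposition}\label{prop:pfaff}
Let $\cR_0$ be polynomially bounded, and let $\cR$ expand $(\cR_0,\exp)$. The theory of $\cR$ is differentially algebraic over that of $\cR_0$ in each of the following cases:
\begin{enumerate}
\item $\cR_0$ has analytic cell decomposition, and all sets definable in $\cR$ are definable in $\cP(\cR_0)$;
\item $\cR_0$ defines $\exp|_{[0,1]}$, and $\cR=(\cR_0,\exp)$.
\end{enumerate}
\end{proposition}
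\begin{proof}
Let $f$ be $\emptyset$-definable in $\cR$, and let $u$ be an independent $r$-tuple. In case (ii), $f$ is given piecewise by compositions of $\cR_0$-definable functions, $\exp$, and $\log$~\cite[Theorem B]{DS00}. All $D^\sigma f(u)$ are then $\cR_0$-definable over the finitely many values of the subterms at $u$.

In case (i), the rank in question depends only on the type of $u$. Each formula in this type defines a set with interior, so we can take $u$ independent over $\R$ in an elementary extension of $\cP(\cR_0)$. By the theorem of the complement of Lion and Speissegger~\cite[Main Theorem and Corollary 1]{LS10}, the graph of $f$ is a finite union of coordinate projections of sets $X\cap W$. Here $X$ is $\cR_0$-definable and $W$ is a nested Rolle leaf, which is an integral manifold of an $\cR_0$-definable distribution $d$. By definable choice, take a point $z$ of such a set that lies above $(u,f(u))$ and is definable over $\R\cup u$.

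Let $Y\subseteq X$ be an $\cR_0$-definable cell of least dimension containing $z$. Then all $\cR_0$-definable maps on $Y$ are smooth near $z$. By the Khovanskii theory in~\cite{LS10}, after shrinking $Y$, the set $Y\cap W$ is an integral manifold of $d\cap TY$. Since $z$ depends smoothly on $u$, this manifold projects submersively at $z$ onto the first $r$ coordinates. So near $z$ there are $\cR_0$-definable vector fields $\xi_1,\dots,\xi_r$ on $Y$, with values in $d\cap TY$, that lift the coordinate vector fields. On $Y\cap W$, the coordinate $Z_{r+1}$ equals $f(Z_1,\dots,Z_r)$. Hence $D^\sigma f(u)=(\xi^\sigma Z_{r+1})(z)$. All these elements are $\cR_0$-definable over $z$ and one finite tuple of real parameters.
\end{proof}

In case (i), $\cP(\cR_0)$ is model complete in the language of nested Rolle leaves~\cite{LS10}, so Corollary~\ref{cor:companion} holds in that language. For the Pfaffian closure of the real field and for $\R_{\exp}$, the axioms simplify.

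\begin{corollary}\label{cor:rcf}
Suppose that $T$ is differentially algebraic over the theory of real closed fields. Then an $H_T$-field is closed if and only if its underlying $H$-field is $\omega$-free, newtonian, and Liouville closed. In particular, $\T$ is model complete as an ordered valued differential exponential field.
\end{corollary}
\begin{proof}
One direction is in Theorem~\ref{thm:closed}. If $K$ is $\omega$-free but not closed, then Proposition~\ref{prop:step} and~\eqref{eq:rank} give a proper differentially algebraic $H$-field extension of $K$ with the same constants. This is impossible if $K$ is newtonian and Liouville closed~\cite[Theorem 16.0.3]{ADH17}. Finally, $\T$ has the three properties by~\cite{ADH17}, it is an $H_T$-field for the theory $T$ of $\R_{\exp}$ (see~\cite{FK21,Ka23}), and this $T$ is model complete~\cite{Wi96}.
\end{proof}

\section{Maximal $\cR$-Hardy fields}\label{sec:hardy}

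Let $\cR$ be any o-minimal expansion of $\R_{\exp}$, in a language in which its theory $T$ is model complete. An $\cR$-Hardy field $H$ is an $H_T$-field with constant field $\R$. An $\cL$-formula holds of a tuple of germs in $H$ if and only if it holds of their values eventually~\cite[Section 5]{DMM94}. Thus an $H$-definable set $X$ has real fibers $X_t$ for large $t$, and likewise for functions.

\begin{lemma}\label{lem:germs}
Let $u$ be a tuple of $C^1$-germs with $u'=\Phi(u)$, where $\Phi$ is $H$-definable. Suppose that for each $H$-definable set $X$, either $u(t)\in X_t$ eventually or $u(t)\notin X_t$ eventually. Then $u$ lies in an $\cR$-Hardy field extending $H$.
\end{lemma}
\begin{proof}
The germs $f(u)$, with $f$ definable over $H$, have eventually constant sign. They form a field closed under definable functions. By $C^1$-cell decomposition and the chain rule, this field is closed under differentiation.
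\end{proof}

We need three properties of maximal Hardy fields in the usual sense.

\begin{fact}[\cite{ADH24}]\label{fact:hardy}
Let $H^*$ be a maximal Hardy field. Then $H^*$ contains $\R$ and is closed under integration and exponentiation. Every monic operator in $H^*[\der]$ is a product of monic operators of order one over $H^*[\sqrt{-1}]$. Every element of $H^*$ has the form $S(h)\pm\frac12(h')^2$ with $h\in H^*$ and $h>\R$.
\end{fact}

In view of~\eqref{eq:schwarz}, the last property says that $H^*$ is Schwarz closed. This holds in every $\omega$-free newtonian Liouville closed $H$-field~\cite[Sections 11.8 and 14.2]{ADH17}. The use of a factorization and a fixed point in the next proof follows~\cite{vdH09,ADH24}.

\begin{theorem}\label{thm:hardy}
Every maximal $\cR$-Hardy field $H$ is closed.
\end{theorem}
\begin{proof}
Fix a maximal Hardy field $H^*\supseteq H$. An integral of an element of $H$ lies in $H^*$, so it is comparable with every element of $H$. By o-minimality and Lemma~\ref{lem:germs}, it lies in $H$. Thus $\der H=H$. So $H$ has no gap, and $\fg$ diverges. An integral of a realization of $\fl$ realizes $\fg$, so $\fl$ diverges too. Hence $\fg$ has order at least $2$.

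Suppose that $s\in H$ realizes $\fs$, and write $s=S(h)\pm\frac12(h')^2$ as in Fact~\ref{fact:hardy}. If $\ell\preceq h$ for some $\ell\in H^{>\R}$, then $s-S(h)\prec(h')^2$, which is false. So $h<H^{>\R}$, and $g=\log h'$ realizes $\fg$. The pair $(g,g')$ lies in all polydiscs of $\fg$, and $g''=\frac12(g')^2+s\mp\frac12\exp(2g)$. Lemmas~\ref{lem:tower}(i) and~\ref{lem:germs} give $g\in H$, a contradiction. So $H$ is $\omega$-free.

Suppose that $\fa$ is a divergent nest in $H$ of finite order $r$, with slope $G$. We use Proposition~\ref{prop:hensel}, with $N$ large in terms of $r$ as specified below. After composing with the inverse of the germ $x$, we may assume that $x$ is the identity germ. It suffices to find a germ $y$ with $F(y)=0$ and $\|J^{r-1}(y-a_n)\|=O(n)$ for all small $n\in M$. For then Proposition~\ref{prop:hensel}(iii) and Lemma~\ref{lem:germs} give $y\in H$, and $\fa$ converges.

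\emph{A right inverse of $A$.} Write $A=(\der-\tau_r)\cdots(\der-\tau_1)$ over $H^*[\sqrt{-1}]$. Since $\tau_1$ is a zero of the Riccati polynomial of $A$, \eqref{eq:rules} gives $\tau_1\preceq w$. Dividing by $\der-\tau_1$ and iterating bounds all $\tau_j$ by a power of $w$ that depends only on $r$. The same kind of bound then holds for the unipotent matrices that convert $J^{r-1}z$ to $\big((\der-\tau_j)\cdots(\der-\tau_1)z\big)_{j<r}$ and back.

Let $u_j\neq0$ be a complex germ with $u_j'=\tau_ju_j$, so $|u_j|\in H^*$. Call $j$ \emph{small} if $|u_j|<M$, and \emph{large} otherwise. As $M/w=M$, we can fix $m\leq m_1$ in $M$ with $w^Nm\prec|u_j|$ for all large $j$. We also take $m$ so small that $G$ is jointly continuous in $t$ and its arguments on the fibers of $Q_m$. On a half-line $[t_0,\infty)$, put
\[
I_jf(t)=u_j(t)\int_{t_0}^tf/u_j\quad(j\text{ small}),\qquad I_jf(t)=-u_j(t)\int_t^\infty f/u_j\quad(j\text{ large}),
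\]
so that $(\der-\tau_j)I_jf=f$. Let $p\in M$ with $p\leq x^rm$, and assume $N\geq r+2$. The germ $p/|u_j|$ is eventually increasing for small $j$, and $x^2p/|u_j|$ is eventually decreasing for large $j$. So if $t_0$ is large enough in terms of $p$, then $|f|\leq p$ implies $|I_jf|\leq xp$ on $[t_0,\infty)$.

For real continuous $f$, put $Bf=\operatorname{Re}(I_1\cdots I_rf)$. Then $ABf=f$. If $N$ was chosen large enough in terms of $r$, then for each $n\leq m$ in $M$ and all large $t_0$,
\begin{equation}\label{eq:inverse}
|f|\leq\epsilon n\ \text{ on }[t_0,\infty)\quad\Longrightarrow\quad\|J^{r-1}Bf\|\leq n/4\ \text{ on }[t_0,\infty).
\end{equation}

\emph{A solution.} Consider the real $C^{r-1}$-functions on $[t_0,\infty)$ with finite norm $\sup\|J^{r-1}z\|/m$. By~\eqref{eq:inverse}, the map $z\mapsto B\big(R_m(J^{r-1}z)\big)$ is a contraction of the closed unit ball. Let $z$ be its fixed point and put $y=a_m+z$. Then $F(y)=0$.

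\emph{The solution realizes $\fa$.} Let $n\prec m$ be in $M$, and put $\zeta=y-a_n$. Increase $t_0$, redefining $B$ accordingly, so that~\eqref{eq:inverse} holds for both $n$ and $m$, and so that
\[
\|J^{r-1}\zeta\|\leq2m,\qquad|A\zeta|\leq\epsilon\|J^{r-1}\zeta\|+\epsilon n\qquad\text{on }[t_0,\infty).
\]
The function $\kappa_0=\zeta-BA\zeta$ satisfies $A\kappa_0=0$ and $\|J^{r-1}\kappa_0\|=O(m)$. Put $\kappa_j=(\der-\tau_j)\kappa_{j-1}$, so that $\kappa_r=0$ and all $\kappa_j=O(w^Nm)$.

We show by descending induction that $\kappa_j=O(p)$ for all $p\in M$. If this holds for $\kappa_j$, then it holds for $I_j\kappa_j$, and $\kappa_{j-1}-I_j\kappa_j=cu_j$ for some complex number $c$. If $j$ is large, then $c=0$ by the choice of $m$. If $j$ is small, then $|u_j|<M$. This completes the induction. In particular, $\|J^{r-1}\kappa_0\|\leq c_0n$ on $[t_0,\infty)$ for some real $c_0$.

For real $\eta>0$, the number $\sigma_\eta=\sup\|J^{r-1}\zeta\|/(n+\eta m)$ is finite, and $|A\zeta|\leq(\sigma_\eta+1)\epsilon(n+\eta m)$. Split $A\zeta$ into two parts in the proportion $n:\eta m$ and apply~\eqref{eq:inverse} to each. This gives $\sigma_\eta\leq c_0+(\sigma_\eta+1)/4$. So $\sigma_\eta$ is bounded independently of $\eta$. Letting $\eta\to0$ yields $\|J^{r-1}\zeta\|=O(n)$.

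Thus all nests of finite order in $H$ converge, and $H$ is closed by Theorem~\ref{thm:closed}.
\end{proof}

\begin{corollary}
Suppose that the theory of $\cR$ is differentially algebraic over a power bounded reduct; for instance, let $\cR$ be the Pfaffian closure of the real field or of $\R_{\an}$.
\begin{enumerate}
\item Every maximal $\cR$-Hardy field is an existentially closed $H_T$-field.
\item Any two maximal $\cR$-Hardy fields are elementarily equivalent over the field of definable germs.
\item Let $y'=\Phi_c(t,y)$ be a definable family of systems and $(X_c)$ a definable family of sets. The set of real $c$ for which there is a non-oscillating solution with $(t,y(t))\in X_c$ eventually is definable in $\cR$.
\end{enumerate}
\end{corollary}
\begin{proof}
Every maximal $\cR$-Hardy field contains the identity germ, and hence the field of definable germs, which is $\omega$-free by (T1). So (i) and (ii) follow from Theorems~\ref{thm:hardy} and~\ref{thm:dalg} and Corollary~\ref{cor:companion}. By Lemma~\ref{lem:germs}, a solution is non-oscillating if and only if it lies in a maximal $\cR$-Hardy field. By (ii), the existence of a solution as in (iii) can be tested in one fixed maximal $\cR$-Hardy field. Now apply Corollary~\ref{cor:companion}(iii).
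\end{proof}

\end{document}
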